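\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=0.8in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Per}{{\rm Per}_s}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\rin}[1]{\underline{\rho_{#1}}}
\newcommand{\rout}[1]{\overline{\rho_{#1}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Round points for powers of the fractional mean curvature]{Convex sets contracting to round points\\ by powers of the fractional mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider convex bodies in $\R^n$ whose boundary moves inwards with speed $H_s^p$, where $H_s$ is the fractional mean curvature. For every $n\ge2$ and $s\in(0,1)$ we show that, if $p\ge p_0(n,s)$, every convex body shrinks to a point and converges to a ball after rescaling. No smoothness, symmetry or pinching is assumed. The proof combines a Harnack inequality, an estimate on the inner and outer radii, and a nonlocal version of Gage's inequality.
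\end{abstract}

\maketitle

\section{Introduction}

Let $E_0\subset\R^n$, with $n\ge2$, be a convex body, that is, a compact convex set with nonempty interior. Given $s\in(0,1)$ and $p>0$, we let its boundary move with outer normal velocity
\begin{equation}\label{flow}
V=-H_s^{\,p}.
\end{equation}
Here $H_s$ is the fractional mean curvature of the evolving set $E_t$, normalized to be $1$ on the unit sphere. We set $\beta:=sp$. A ball which disappears at time $T$ has radius
\begin{equation}\label{radius}
R(t)=\big((1+\beta)(T-t)\big)^{\frac1{1+\beta}},
\end{equation}
and we ask whether every convex body behaves in this way near its extinction time.

Fractional mean curvature was introduced in \cite{CRS} as the first variation of the fractional perimeter; the definitions are in \S\ref{S2}. It depends on the whole set, and for a bounded convex set it is positive even on flat parts of the boundary. A slab also has positive curvature, and it collapses in finite time. A long and thin body can therefore lose most of its width before its ends have moved appreciably.

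For the {\em classical} mean curvature flow our question was answered by Huisken \cite{Hu} and, in the plane, by Gage and Hamilton \cite{Gage,GH}: convex bodies contract to round points. Extending this result to other speeds has been a central theme ever since. It holds for large enough powers of the curvature of plane curves \cite{A98} and of the Gauss curvature \cite{BCD}, and for the elementary symmetric functions of the principal curvatures \cite{LWZZ}. For powers of the mean curvature and more general speeds, it was proved in \cite{Sch,AM} under a pinching condition.

In the fractional setting, weak solutions were constructed in \cite{Imbert,CMP}. For $p=1$, smooth solutions exist for a short time \cite{JL20} and convexity is preserved \cite{CNR}. Cinti, Sinestrari and Valdinoci \cite{CSV} studied the {\em volume preserving} flow, also with nonlinear speeds such as $H_s^p$. They proved convergence to a sphere under a regularity assumption, which was later removed for $p=1$ in \cite{CN22,JL23}. Their method uses the monotonicity of the isoperimetric ratio provided by the volume constraint, and they left the contracting case open. In that case the best result known to us is due to Cesaroni and Novaga \cite{CN26}, for $p=1$. They show that small perturbations of a sphere contract to round points if $s$ exceeds an explicit value $s_*(n)$, and that the sphere is unstable if $s<s_*(n)$. They also find nonspherical convex self-similar solutions for some $s$ near $s_*(n)$. Thus a round point theorem requires some restriction on $p$ and $s$.

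We prove that {\em a lower bound on $p$ is the only restriction needed}. To our knowledge, this is the first round point theorem for a contracting fractional curvature flow which applies to all convex bodies.

\begin{thm}\label{main}
For every $n\ge2$ and $s\in(0,1)$ there exists $p_0=p_0(n,s)$ with the following property. Let $p\ge p_0$ and let $E_0\subset\R^n$ be any convex body. Then the solution $E_t$ of \eqref{flow} shrinks to a point $x_*$ at a finite time $T$, and
$$
\frac{E_t-x_*}{R(t)}\longrightarrow \overline{B_1}\qquad\mbox{as }t\to T.
$$
The convergence holds in the Hausdorff distance, at the rate of a positive power of $T-t$, and the boundaries converge in $C^{1,\alpha}$ for every $\alpha<s$.
\end{thm}

No regularity of the solution is assumed. The solution in Theorem \ref{main} is the one given by the next result, which holds for every power, including $p=1$.

\begin{thm}\label{exist}
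Let $p>0$ and let $E_0$ be a convex body. There exist $T\in(0,+\infty)$ and a decreasing family of nonempty compact convex sets $E_t$, $t\in[0,T]$, starting from $E_0$, such that $|E_T|=0$ and the arrival time $u(x):=\max\{t:x\in E_t\}$ has the following properties:
\begin{itemize}
\item[(i)] $u^{1/(1+\beta)}$ is concave in $E_0$;
\item[(ii)] $|\nabla u(x)|\,H_s(E_{u(x)},x)^p=1$ for almost every $x\in E_0$.
\end{itemize}
Moreover, $E_t$ coincides with any smooth solution of \eqref{flow} starting from $E_0$, as long as the latter exists.
\end{thm}

For smooth and strictly convex solutions, (i) says that $t^{\beta/(1+\beta)}H_s^p$ is nondecreasing at points with a fixed normal. This is the fractional counterpart of the Harnack inequality of Hamilton \cite{Ha} and Andrews \cite{A94}. For its relation with the concavity of the arrival time, see \cite{BL}.

The proof of Theorem \ref{main} has two further steps. Let $\rin E$ and $\rout E$ be the inner and outer radii of $E$, let $\mu$ be the surface measure, and set
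$$
\mathcal I_s(E):=\frac{\Per(E)^n}{|E|^{n-s}},\qquad
\delta(E):=\log\frac{\mathcal I_s(E)}{\mathcal I_s(B_1)}\ge0,\qquad
\lambda(E):=\frac{(n-s)\,\Per(E)}{n\,|E|}.
$$
The first step is modelled on Gage's inequality $\int\kappa^2\ge\pi L/A$ for convex curves \cite{Gage}.

\begin{thm}\label{gage}
There exist $C,c>0$, depending only on $n$ and $s$, such that for every convex body $E$ and every $p\ge C\big(1+\log(\rout E/\rin E)\big)$ we have
$$
\left(\frac1{\mu(\partial E)}\int_{\partial E}H_s^p\,d\mu\right)^{\frac1p}\ge\lambda(E)\,\big(1+c\min\{\delta(E),1\}\big).
$$
\end{thm}

This makes the isoperimetric ratio decrease, without any volume constraint, as long as $\rout{E_t}/\rin{E_t}$ is below a threshold which is exponential in $p$. The second step, Theorem \ref{radii}, shows that every solution eventually falls below this threshold. Here the nonlocal nature of the flow is essential. Two distant cross-sections of a thin body see the rest of the body differently, so their Minkowski average has strictly smaller curvature than the average of their curvatures. The gain is only a negative power of the ratio of the radii. However, once it is recorded as a {\em time delay}, it survives while the body shrinks, until it is no longer negligible with respect to the remaining lifetime.

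Our value of $p_0$ is not explicit and is presumably far from optimal. We also do not study regularity beyond the class $C^{1,s}$.
\medskip

The contents of the remaining sections are the following:
\begin{itemize}
\item Section \ref{S2} collects some properties of $H_s$ on convex sets;
\item in Section \ref{S3} we construct the flow and prove Theorem \ref{exist};
\item in Section \ref{S4} we bound the ratio of the radii along a sequence of times;
\item Section \ref{S5} contains the proof of Theorem \ref{gage};
\item in Section \ref{S6} we conclude the proof of Theorem \ref{main}.
\end{itemize}

\section{Preliminaries}\label{S2}

Unless otherwise stated, $C$ and $c$ are positive constants which depend only on $n$ and $s$, and {\em not on $p$}. We write $\co A$ for the convex hull of $A$ and $h_A(\nu):=\sup_{x\in A}x\cdot\nu$, with $h_\emptyset=-\infty$. A point $x\in A$ with $x\cdot\nu=h_A(\nu)$ is called a {\em $\nu$-support point} of $A$.

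Let $K_\ep(z):=(\ep^2+|z|^2)^{-(n+s)/2}$ and $K:=K_0$. For $x\in\partial E$ we set
$$
H_s^\ep(E,x):=\frac1\gamma\int_{\R^n}(\chi_{E^c}-\chi_E)(y)\,K_\ep(x-y)\,dy,\qquad H_s:=\lim_{\ep\to0^+}H_s^\ep,
$$
where $\gamma=\gamma(n,s)$ is such that $H_s=1$ for the unit ball. The fractional perimeter is
$$
\Per(E):=\frac1\gamma\int_E\int_{E^c}K(x-y)\,dx\,dy,
$$
and $\Per^\ep$ is defined in the same way with $K_\ep$.

Let $E$ be compact and convex, let $x$ be a $\nu$-support point, and let $\Pi:=\{y:(y-x)\cdot\nu\le0\}$. Since $K_\ep$ is even and $E\subset\Pi$, the quantity $H_s^\ep(E,x)$ is nonnegative and increases, as $\ep\to0^+$, to
\begin{equation}\label{chord}
H_s(E,x)=\frac2\gamma\int_{\Pi\setminus E}K(x-y)\,dy=\frac2{s\gamma}\int_{\{\omega\in\Sp:\ \omega\cdot\nu<0\}}\ell_{E,x}(\omega)^{-s}\,d\omega\ \in(0,+\infty].
\end{equation}
Here $\ell_{E,x}(\omega):=\max\{r\ge0:x+r\omega\in E\}$. The last integral is a dual quermassintegral, see \cite{LXYZ}. We set $\RR:=H_s^{-1/s}$, so that $H_s^p=\RR^{-\beta}$.

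\begin{lem}\label{basic}
Let $x$ and $y$ be $\nu$-support points of the compact convex sets $E$ and $F$.

{\bf (i)} If $E\subset F$ and $x=y$, then $H_s(F,x)\le H_s(E,x)$.

{\bf (ii)} For $a,b>0$ we have $\RR(aE+bF,ax+by)\ge a\,\RR(E,x)+b\,\RR(F,y)$.

{\bf (iii)} Let $x_j$ be $\nu_j$-support points of compact convex sets $E_j$, with $(x_j,\nu_j)\to(x,\nu)$. If all limit points of sequences $y_j\in E_j$ belong to $E$, then $H_s(E,x)\le\liminf H_s(E_j,x_j)$.

{\bf (iv)} If $E\cap B_{2w}(x)\subset\{z:|(z-x)\cdot e|\le w\}$ for some $e\in\Sp$, then $H_s(E,x)\ge c\,w^{-s}$.
\end{lem}

\begin{proof}
Part (i) is clear. For (ii), combine $\ell_{aE+bF,ax+by}\ge a\,\ell_{E,x}+b\,\ell_{F,y}$ with the reverse Minkowski inequality for the exponent $-s$. In (iii) we have $\limsup\ell_{E_j,x_j}\le\ell_{E,x}$, and Fatou's lemma applies. In (iv), the part of $B_{2w}(x)$ outside the slab is disjoint from $E$ and symmetric about $x$. Hence half of its mass with respect to $K(x-\cdot)$ lies in $\Pi\setminus E$.
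\end{proof}

By John's theorem, after a translation a convex body satisfies $\JJ\subset E\subset n\JJ$, where $\JJ$ is an ellipsoid centered at the origin. We denote its semiaxes by $a_1\le\dots\le a_n$ and their directions by $e_1,\dots,e_n$. Then $a_1\le\rin E\le na_1$ and $a_n\le\rout E\le na_n$. The function
$$
N(z):=\int_0^{\infty}|E\setminus(E+rz)|\,\frac{dr}{r^{1+s}}
$$
is even, subadditive and homogeneous of degree $s$, and $\gamma\,\Per(E)=\int_{\Sp}N\,d\omega$. If $\pm a\omega\in E$ and $r\le a$, then $(1-r/a)E\subset E\cap(E+r\omega)$. Therefore
\begin{equation}\label{Nbound}
N(\omega)\le C\,|E|\,a^{-s}\qquad\mbox{if }\omega\in\Sp\mbox{ and }\pm a\omega\in E.
\end{equation}
On the other hand, $E$ and $E+z$ are disjoint if $|z\cdot e_1|>2na_1$. It follows that
\begin{equation}\label{perbound}
c\,|E|\,a_1^{-s}\le\Per(E)\le C\,|E|\,a_1^{-s},\qquad
c\,\big(\rout E/\rin E\big)^{s}\le\mathcal I_s(E)\le C\,\big(\rout E/\rin E\big)^{ns}.
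\end{equation}
The lower bound for $\mathcal I_s$ is contained in \cite[Proposition 3.1]{CSV}.

\begin{lem}\label{virial}
If $E$ is a convex body, then $H_s\in L^1(\partial E)$ and, for every matrix $A$,
\begin{equation}\label{linear}
\int_{\partial E}H_s\;Ax\cdot\nu\,d\mu=\frac1\gamma\int_{\Sp}\big(2\operatorname{tr}A-(n+s)A\omega\cdot\omega\big)\,N(\omega)\,d\omega.
\end{equation}
In particular,
\begin{equation}\label{mean}
\int_{\partial E}H_s\;x\cdot\nu\,d\mu=(n-s)\,\Per(E),\qquad\int_{\partial E}\big(H_s-\lambda(E)\big)\,x\cdot\nu\,d\mu=0.
\end{equation}
\end{lem}

\begin{proof}
We differentiate $\Per^\ep((I+tA)E)$ at $t=0$, first as a domain variation and then by changing variables. This gives
$$
\int_{\partial E}H_s^\ep\;Ax\cdot\nu\,d\mu=\frac1\gamma\int_E\int_{E^c}\big(2\operatorname{tr}A\;K_\ep(x-y)+\nabla K_\ep(x-y)\cdot A(x-y)\big)\,dx\,dy.
$$
The integrand on the right is bounded by $C|A|K(x-y)$. Taking $A=I$ and the origin in the interior of $E$, monotone convergence shows that $H_s\in L^1(\partial E)$. Then \eqref{linear} follows by dominated convergence, and \eqref{mean} is the case $A=I$.
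\end{proof}

\section{Existence of the flow and Harnack inequality}\label{S3}

We use Perron's method, together with a convex envelope argument in the spirit of \cite{ALL}. Let $\mathcal A\subset\R^n\times[0,+\infty)$ be a compact set with time slices $A_t$. We call $\mathcal A$ an {\em inner barrier} if $A_0\subset E_0$ and
\begin{equation}\label{sub}
\liminf_{\ep\to0^+}\frac{h_{A_{t-\ep}}(\nu)-h_{A_t}(\nu)}{\ep}\ge H_s(\co A_t,x)^p
\end{equation}
for every $t>0$, every $\nu\in\Sp$ and every $\nu$-support point $x$ of $A_t$.

By Lemma \ref{basic}-(i), the union of two inner barriers is an inner barrier. Suppose that $A_{t''}\neq\emptyset$ and that the right-hand side of \eqref{sub} is larger than some $k\ge0$ for $t\in(t',t'']$. Then the upper semicontinuous function $h_{A_t}(\nu)+kt$ can attain its maximum over $[t',t'']$ only at $t'$, so that
\begin{equation}\label{integrated}
h_{A_{t'}}(\nu)> h_{A_{t''}}(\nu)+k\,(t''-t').
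\end{equation}
With $k=0$ this gives $A_t\subset E_0$. Using also Lemma \ref{basic}-(iv), we see that all inner barriers lie in a fixed bounded set.

\begin{prop}\label{perron}
There is a largest inner barrier. It is convex in the variables $(x,b)$, where $b:=t^{1/(1+\beta)}$.
\end{prop}

\begin{proof}
In this proof we label the slices by $b$. Condition \eqref{sub} becomes
\begin{equation}\label{subb}
\liminf_{\ep\to0^+}\frac{h_{A_{(1-\ep)b}}(\nu)-h_{A_b}(\nu)}{\ep}\ge(1+\beta)\,b^{1+\beta}\,\RR(\co A_b,x)^{-\beta}.
\end{equation}
We first show that the convex hull $\mathcal C$ of an inner barrier $\mathcal A$, in the variables $(x,b)$, is an inner barrier. Let $x$ be a $\nu$-support point of $C_b$, with $b>0$. Write $(x,b)$ as a convex combination $\sum\alpha_i(x_i,b_i)$ of points of $\mathcal A$, with $\alpha_i>0$. We have $C_{(1-\ep)b}\supset\sum\alpha_i\co A_{(1-\ep)b_i}$ for small $\ep\ge0$. In particular, $x_i$ is a $\nu$-support point of $A_{b_i}$. Setting $\RR_i:=\RR(\co A_{b_i},x_i)$, the left-hand side of \eqref{subb} for $\mathcal C$ is at least
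$$
(1+\beta)\sum_{b_i>0}\alpha_i\,b_i^{1+\beta}\,\RR_i^{-\beta}\ge(1+\beta)\,b^{1+\beta}\Big(\sum\alpha_i\RR_i\Big)^{-\beta}\ge(1+\beta)\,b^{1+\beta}\,\RR(C_b,x)^{-\beta}.
$$
Here we used H\"older's inequality and Lemma \ref{basic}-(i), (ii).

Hence the closure $\mathcal K$ of the union of all inner barriers is the limit of an increasing sequence $\mathcal C^j$ of convex inner barriers. It remains to check \eqref{subb} for $\mathcal K$. Let $x$ be a $\nu$-support point of its slice $K_b$, with $b>0$, and let $-F$ be the left derivative at $b$ of the concave function $h_{K_b}(\nu)$. We may assume that $F$ is finite, and then $(\nu,F)$ is an outer normal to $\mathcal K$ at $(x,b)$. Let $(x_j,b_j)$ maximize
$$
(y,b')\mapsto y\cdot\nu+Fb'-|y-x|^2-(b'-b)^2
$$
over $\mathcal C^j$. Then $(x_j,b_j)\to(x,b)$, and $\mathcal C^j$ has at this point an outer normal $(\nu_j,F_j)\to(\nu,F)$. By \eqref{subb} we have $F_j/|\nu_j|\ge(1+\beta)\,b_j^\beta\,H_s(C^j_{b_j},x_j)^p$. We conclude by Lemma \ref{basic}-(iii).
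\end{proof}

From now on, $E_t$ denotes the slices of the largest inner barrier, and $T$ is the last time at which they are nonempty. The slice at time $0$ is the given body, since $E_0\times\{0\}$ is an inner barrier, and $T>0$, since a small shrinking ball is an inner barrier. By \eqref{integrated} and Proposition \ref{perron}, the sets $E_t$ are convex, decreasing and continuous in $t$. For $0<t<T$ they have nonempty interior and $\partial E_t=\{u=t\}$.

\begin{lem}\label{prop}
{\bf (i)} Let $\mathcal A\subset\R^n\times[t',t'']$ be compact, with $A_{t'}\subset E_{t'}$. If \eqref{sub} holds for $t>t'$ at all support points $x\in A_t\setminus E_t$, then $A_t\subset E_t$ for all $t\in[t',t'']$.

{\bf (ii)} Let $x$ be a $\nu$-support point of $E_t$, with $t>0$, and let $F<H_s(E_t,x)^p$. Then there exists $\xi\in\R^n$ such that $\xi\cdot\nu>F$ and $x+\ep\xi\in E_{t-\ep}$ for small $\ep>0$.

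{\bf (iii)} If $T/2\le t\le t'\le t''\le T$, $t<t''$ and $2\,\frac{t'-t}{t''-t}\le\eta\le1$, then $(1-\eta)E_t+\eta E_{t''}\subset E_{t'}$.

{\bf (iv)} If $T/2<t<t''\le T$, $x$ is a $\nu$-support point of $E_t$ and $q\in E_{t''}$, then
$$
H_s(E_t,x)^p\le\frac{2\,(x-q)\cdot\nu}{t''-t}.
$$

{\bf (v)} We have $\frac1{1+\beta}\,(\rin{E_t})^{1+\beta}\le T-t\le(C\rin{E_t})^{1+\beta}$.
\end{lem}

\begin{proof}
In (i), the union of $\mathcal A$ with the largest inner barrier is again an inner barrier.

For (ii), fix $F<F'<H_s(E_t,x)^p$. If $t'<t$ is close to $t$, then \eqref{sub} gives $y\in E_{t'}$ with $(y-x)\cdot\nu>F'(t-t')$. By Proposition \ref{perron},
$$
x+m(\ep)(y-x)\in E_{t-\ep},\qquad\mbox{where }m(\ep):=\frac{b(t)-b(t-\ep)}{b(t)-b(t')}.
$$
Since $m'(0)(t-t')\to1$ as $t'\to t$, we can take $\xi=m_0(y-x)$ with $m_0$ slightly smaller than $m'(0)$.

Part (iii) follows from Proposition \ref{perron}, because $db/dt$ varies by a factor at most $2$ on $[T/2,T]$. For (iv), apply (iii) to the points $x+\ep\xi\in E_{t-\ep}$ and $q$, with $\eta=2\ep/(t''-t)$. This gives $(1-\eta)\,\ep\,\xi\cdot\nu\le\eta\,(x-q)\cdot\nu$, and we let $\ep\to0^+$.

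The first inequality in (v) follows from (i), applied to a shrinking ball. For the second one, $E_t$ and all later slices lie in a slab of width $w=2n\rin{E_t}$. By Lemma \ref{basic}-(iv) and \eqref{integrated}, we have $c^pw^{-\beta}(T-t)\le w$, and $c^{-p}=(c^{-1/s})^\beta$.
\end{proof}

\begin{lem}\label{avoid}
Let $G_t$, $t\in[t',t'']$, be a smooth compact solution of \eqref{flow}, with $G_{t'}$ convex. If $G_{t'}\subset E_{t'}$, then $G_t\subset E_t$ for all $t\in[t',t'']$. If $G_{t'}\supset E_{t'}$, then $G_t\supset E_t$ for all $t\in[t',t'']$.
\end{lem}

\begin{proof}
At points of negative curvature, if any, $H_s^p$ is read as $|H_s|^{p-1}H_s$. At support points we have $H_s(G_t,x)\ge H_s(\co G_t,x)$, so the first claim follows from Lemma \ref{prop}-(i).

For the second one, we dilate the solution slightly and slow it down. We obtain sets $\hat G_t$ which move with velocity $-(1-\ep)H_s^p$ and contain $E_{t'}$ in their interior at time $t'$. Suppose that $E_t$ touches $\partial\hat G_t$ for a first time at a point $x$. The two sets have a common normal $\nu$ there, and $H_s(\hat G_t,x)\le H_s(E_t,x)$. Lemma \ref{prop}-(ii) then gives points of $E_{t-\ep'}$ outside $\hat G_{t-\ep'}$ for small $\ep'>0$, which is a contradiction. It remains to let the modification tend to zero.
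\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
In view of Proposition \ref{perron} and Lemmata \ref{prop}-(v) and \ref{avoid}, only (ii) has to be proved. By concavity, at almost every $x_0\in E_0$ we have $t_0:=u(x_0)\in(0,T)$, and $u$ has a second order expansion with $\nabla u(x_0)\neq0$. Lemma \ref{prop}-(ii) gives $|\nabla u(x_0)|\,H_s(E_{t_0},x_0)^p\le1$. Suppose that this inequality is strict.

Choose $L$ large and $r$ small, so that
$$
\varphi(y):=t_0+\nabla u(x_0)\cdot(y-x_0)-L|y-x_0|^2\le u(y)-|y-x_0|^2\qquad\mbox{in }B_r(x_0).
$$
For small $\ep>0$, let $A_t$ be the union of $E_t$ and $\{\varphi+\ep\ge t\}\cap B_r(x_0)$. Let $x\in A_t\setminus E_t$ be a $\nu$-support point of $A_t$. Then $|x-x_0|\le\sqrt\ep$, $\varphi(x)+\ep=t$ and $\nu=-\nabla\varphi(x)/|\nabla\varphi(x)|$. Moreover, the left-hand side of \eqref{sub} is at least $1/|\nabla\varphi(x)|$.

The set $\co A_t$ contains a ball tangent at $x$ whose radius does not depend on $\ep$. Hence its chords from $x$ have length at least a fixed multiple of $|\omega\cdot\nu|$. It also contains $E_t$, which tends to $E_{t_0}$ as $\ep\to0^+$, and the open chords of $E_{t_0}$ from $x_0$ with $\omega\cdot\nabla u(x_0)>0$ lie in the interior of $E_{t_0}$. Since $|\omega\cdot\nu|^{-s}$ is uniformly integrable, \eqref{chord} yields
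$$
H_s(\co A_t,x)\le H_s(E_{t_0},x_0)+o(1).
$$
So \eqref{sub} holds at $x$ if $\ep$ is small, and $A_t\subset E_t$ by Lemma \ref{prop}-(i). This is impossible, since $x_0\in A_{t_0+\ep}$.
\end{proof}

\begin{cor}\label{evol}
The functions $|E_t|$ and $\Per(E_t)$ are locally absolutely continuous in $(0,T)$, and for almost every $t$
$$
\frac d{dt}|E_t|=-\int_{\partial E_t}H_s^p\,d\mu,\qquad\frac d{dt}\Per(E_t)=-\int_{\partial E_t}H_s^{p+1}\,d\mu.
$$
\end{cor}

\begin{proof}
Let $0<t<t'<T$ and $G:=E_t\setminus E_{t'}$. The function $\operatorname{sign}(u(x)-u(y))\,K_\ep(x-y)$ is antisymmetric, so its integral over $G\times G$ vanishes. This gives
$$
\Per^\ep(E_t)-\Per^\ep(E_{t'})=\int_GH_s^\ep(E_{u(x)},x)\,dx,
$$
and we can let $\ep\to0^+$ by monotone convergence. Both formulas now follow from the coarea formula and Theorem \ref{exist}-(ii).
\end{proof}

\section{Bounds on inner and outer radii}\label{S4}

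This section is devoted to the following estimate. Its right-hand side does not depend on $E_0$ and grows only polynomially in $p$.

\begin{thm}\label{radii}
There exist $p_1$ and $C_0$, depending only on $n$ and $s$, such that for every $p\ge p_1$ and every convex body $E_0$
$$
\liminf_{t\to T}\ \rout{E_t}\big/\rin{E_t}\le n\,p^{C_0}.
$$
\end{thm}

We need two lemmata on convex bodies. The first one describes the effect of a slowly varying contraction of the cross-sections. We write $y=y'+y''$ according to an orthogonal splitting $\R^n=U'\oplus U''$, with both factors nontrivial.

\begin{lem}\label{deform}
Let $0<W\le d_*\le D$, and let $E$ be a convex body such that $0\in E$ and $|y''|\le W$ on $E$. Let $\eta_0\le c$, and let $\eta\in C^{1,1}(U')$ satisfy
$$
0\le\eta\le\eta_0,\qquad|\nabla\eta|\le C\eta_0/d_*,\qquad|D^2\eta|\le C\eta_0/d_*^2.
$$
Define
\begin{equation}\label{defZ}
\Phi(y):=y-\eta(y')\,y'',\qquad Z:=\Phi\big(E\cap\{|y'|\le D\}\big)\cup(1-\eta_0)E.
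\end{equation}
Suppose that $x\in E$, that $|x'|\le D/2$, and that $\Phi(x)$ is a $\nu$-support point of $Z$. Let $A$ be the differential of $\Phi$ at $x$. Then $A^T\nu$ is an outer normal to $E$ at $x$, we have $|A-I|\le\eta(x')+C\eta_0W/d_*$, and
$$
H_s(\co Z,\Phi(x))\le\big(1+C\eta(x')+C\eta_0(W/d_*)^s\big)\,H_s(E,x).
$$
\end{lem}

\begin{proof}
The first claim holds because $\nu\cdot\Phi$ has a local maximum over $E$ at $x$. The second one follows from $Az=z-\eta(x')z''-(\nabla\eta(x')\cdot z')\,x''$.

The point $\Phi(x)$ is then a $\nu$-support point of $\tilde E:=\Phi(x)+A(E-x)$. A linear change of variables in the first integral of \eqref{chord} gives
$$
H_s(\tilde E,\Phi(x))\le(1+C|A-I|)\,H_s(E,x).
$$
Let $y=x+z\in E$. If $|y'|\le D$, then
$$
\Phi(y)-\Phi(x)-Az=-\big(\eta(y')-\eta(x')-\nabla\eta(x')\cdot z'\big)\,x''-\big(\eta(y')-\eta(x')\big)\,z'',
$$
and the norm of this vector is at most $C\eta_0\min\{|z|^2,W|z|\}/d_*$. If $|y'|>D$, then $|z|\ge D/2$ and $|(1-\eta_0)y-\Phi(x)-Az|\le C\eta_0|z|$. Hence the points of $\tilde E$ whose distance from $\Phi(x)$ is between $r$ and $2r$ lie within distance
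$$
\psi(r):=C\eta_0\left(\frac{\min\{r^2,Wr\}}{d_*}+r\,\chi_{\{r\ge D/8\}}\right)
$$
from $\co Z$.

The level sets of the distance from $\co Z$ are convex hypersurfaces, and so they have area at most $Cr^{n-1}$ in a ball of radius $2r$. Therefore the part of $\tilde E\setminus\co Z$ in the annulus under consideration has volume at most $Cr^{n-1}\psi(r)$. Summing over dyadic values of $r$, we obtain from \eqref{chord}
$$
H_s(\co Z,\Phi(x))-H_s(\tilde E,\Phi(x))\le C\sum_r\frac{\psi(r)}{r^{1+s}}\le C\eta_0\left(\frac{W^{1-s}}{d_*}+\frac1{D^s}\right)\le\frac{C\eta_0}{d_*^s}.
$$
Since $H_s(E,x)\ge cW^{-s}$ by Lemma \ref{basic}-(iv), the proof is complete.
\end{proof}

The second lemma quantifies the gain produced by Minkowski averaging.

\begin{lem}\label{strict}
Let $F^+,F^-\subset B_L$ be convex bodies which have the origin as a common $\nu$-support point. Suppose that $F^-$ contains a ball of radius $w/2$, and that $h_{F^-}(e)\ge h_{F^+}(e)+w$ for some $e\in\Sp$. Then
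$$
H_s\Big(\frac{F^++F^-}2,0\Big)\le\frac{H_s(F^+,0)+H_s(F^-,0)}2-c\,w^{-s}\Big(\frac wL\Big)^{4n+1}.
$$
\end{lem}

\begin{proof}
We contract the given ball by the factor $w/(4L)$ towards an $e$-support point of $F^-$. This yields a ball of radius $w^2/(8L)$ contained in $F^-\setminus F^+$. Using polar coordinates, we find that $\ell_\pm:=\ell_{F^\pm,0}$ satisfy
$$
\int_{\{\omega\cdot\nu<0\}}|\ell_+-\ell_-|\,d\omega\ge c\,L^{1-n}\,|F^-\setminus F^+|\ge c\,w\,(w/L)^{2n-1}.
$$
Moreover, since $\ell_\pm\le L$,
$$
\Big(\frac{\ell_++\ell_-}2\Big)^{-s}\le\frac{\ell_+^{-s}+\ell_-^{-s}}2-c\,L^{-2-s}(\ell_+-\ell_-)^2.
$$
The claim follows from \eqref{chord} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radii}]
Set $m:=8n+5$, and assume that $p\ge2$ and $1+\beta\ge16\,n(n+1)\,m$. The constants $C_1,C_2,C_3\ge1$ below depend only on $n$ and $s$, and $C_0$ is chosen after them.
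\smallskip

{\em Step 1: choice of the time and of the scales.} By Lemma \ref{prop}-(v), the continuous function
$$
G(t):=|E_t|\,(T-t)^{-\frac{n+1}{1+\beta}}
$$
tends to $+\infty$ as $t\to T$. Hence there are times $t_*$, arbitrarily close to $T$, such that $G(t)\le G(t_*)$ for all $t\le t_*$. We fix one of them and translate so that $\JJ\subset E_{t_*}\subset n\JJ$. Let $\Lambda:=a_n/a_1$. We show that, if $t_*$ is close enough to $T$, the inequality $\Lambda\ge p^{C_0}$ leads to a contradiction. This proves the theorem.

We write $\tau:=t_*-t$ and set
$$
\kappa:=\Lambda^{-m},\qquad\tau_0:=T-t_*,\qquad\tau_1:=C_1^{1+\beta}\tau_0,\qquad\tau_2:=4\kappa^{-2}\tau_1.
$$
By Lemma \ref{prop}-(v), we have $\Lambda\le C\operatorname{diam}(E_0)\,\tau_0^{-1/(1+\beta)}$. Since $2m<1+\beta$, it follows that $\tau_2\to0$ as $t_*\to T$, and we may assume that $t_*-\tau_2>T/2$.

A convex set which contains $\JJ$ and has volume $B|\JJ|$ is contained in $CB\JJ$. Thus the choice of $t_*$ gives
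\begin{equation}\label{back}
\JJ\subset E_t\subset C\,(1+\tau/\tau_0)^{\frac{n+1}{1+\beta}}\,\JJ\subset\Lambda^{\frac1{4n}}\JJ\qquad\mbox{for }0\le\tau\le\tau_2.
\end{equation}
The last inclusion holds for large $C_0$, because the factor in the middle is at most $CC_1^{n+1}\Lambda^{1/(8n)}$.

There is an index $k$ such that $a_{k+1}\ge\Lambda^{1/n}a_k$. Let $U''$ be spanned by $e_1,\dots,e_k$, let $U'$ be its orthogonal complement, and set
$$
W:=\Lambda^{\frac1{4n}}a_k,\qquad d:=\sqrt{a_ka_{k+1}},\qquad D:=a_{k+1},\qquad d_*:=\frac d{C_2\,p\,\log(\tau_2/\tau_0)}.
$$
For $0\le\tau\le\tau_2$ we have $|y''|\le W$ on $E_t$. Moreover,
\begin{equation}\label{axis}
\{y'\in U':|y'|\le D\}\subset E_{t_*}.
\end{equation}
Note that $W/d\le\Lambda^{-1/(4n)}$, $d/D\le\Lambda^{-1/(2n)}$ and $\log(\tau_2/\tau_0)\le Cp\log\Lambda$. Therefore, by taking $C_0$ large,
\begin{equation}\label{small}
p\,(W/d_*)^s\quad\mbox{and}\quad p^2\,d/D\quad\mbox{can be made as small as we wish.}
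\end{equation}

{\em Step 2: the barrier.} We work in the time interval where $\tau_0\le\tau\le\tau_2$. We define the delay $g$ and the delayed time $\sigma$ by
$$
g(t):=\tau\,\min\left\{\kappa\Big(\sqrt{\tau_2/\tau}-1\Big),\ \frac1{C_3\,p}\right\},\qquad\sigma(t):=t-g(t).
$$
Then $g=0$ for $\tau=\tau_2$, the ratio $g/\tau$ is nondecreasing in $t$, and $g=\tau/(C_3p)$ for $\tau\le\tau_1$. Denoting left time derivatives by a dot, a direct computation gives
\begin{equation}\label{gode}
\dot g+\frac g{2\tau}\le\frac\kappa2,\qquad\frac12\le\dot\sigma\le2.
\end{equation}

Fix a nondecreasing function $\zeta\in C^{1,1}(\R)$ such that $\zeta(r)=(r_+)^2$ for $r\le3/4$ and $\zeta(r)=1$ for $r\ge1$. Let $q_\pm:=\pm4d\,e_n$ and
$$
\eta_0(t):=\frac{8g}\tau,\qquad r(t):=d+d\,\frac{\log(\tau/\tau_0)}{\log(\tau_2/\tau_0)},\qquad\eta_\pm(y',t):=\eta_0(t)\,\zeta\Big(\frac{|y'-q_\pm|-r(t)}{d_*}\Big).
$$
We have $d\le r\le2d$ and $-\dot r/d_*=C_2p/\tau$. Since $\zeta'\ge\zeta$ where $\zeta<1/2$, and $\eta_0$ is nondecreasing,
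\begin{equation}\label{etadot}
\dot\eta_\pm\ge\frac{C_2\,p}\tau\,\eta_\pm\qquad\mbox{where }\eta_\pm<\eta_0/2.
\end{equation}
Let $\Phi^\pm_t$ and $Z^\pm_t$ be given by \eqref{defZ}, with $E=E_{\sigma(t)}$ and $\eta=\eta_\pm(\cdot,t)$. We claim that
\begin{equation}\label{claim}
A_t:=\frac{Z_t^++Z_t^-}2\subset E_t\qquad\mbox{for }\tau_0\le\tau\le\tau_2.
\end{equation}

{\em Step 3: proof of \eqref{claim}.} For $\tau=\tau_2$ we have $A_t=E_t$. By Lemma \ref{prop}-(i), it is enough to verify \eqref{sub} at a $\nu$-support point $X$ of $A_t$ which does not belong to $E_t$. We write $X=(P_++P_-)/2$, where $P_\pm$ is a $\nu$-support point of $Z_t^\pm$.

By \eqref{axis}, each point of $Z_t^\pm$ has the form $(1-\eta)x+\eta q$, with $x\in E_\sigma$, $q\in E_{t_*}$ and $0\le\eta\le\eta_0$. In particular, $Z_t^\pm\subset E_\sigma$. Suppose that $\eta\ge\eta_0/2$ for one of the points $P_\pm$. Then $X\in(1-\bar\eta)E_\sigma+\bar\eta E_{t_*}$ for some $\bar\eta\ge2g/\tau$, and Lemma \ref{prop}-(iii) gives $X\in E_t$, which is excluded. We conclude that
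$$
P_\pm=\Phi_t^\pm(x_\pm),\qquad x_\pm\in E_\sigma,\qquad\eta_\pm(x_\pm',t)<\eta_0/2,\qquad|x_\pm'-q_\pm|\le3d.
$$

We now estimate the speed of $Z^+_t$ and of $Z^-_t$, omitting the sign. Let $A$ be the differential of $\Phi_t$ at $x$, and let $H:=H_s(E_\sigma,x)$ and $\eta:=\eta(x',t)$. By Lemma \ref{deform}, the vector $A^T\nu$ is an outer normal to $E_\sigma$ at $x$. We apply Lemma \ref{prop}-(iv) with $q=x'\in E_{t_*}$. Since $Ax''=(1-\eta)x''$, we find
\begin{equation}\label{speed}
\frac\tau2\,|A^T\nu|\,H^p\le x''\cdot A^T\nu=(1-\eta)\,x''\cdot\nu\le x''\cdot\nu.
\end{equation}
Let $\xi$ be given by Lemma \ref{prop}-(ii) at the point $x\in E_\sigma$, and let $\ep':=\sigma(t)-\sigma(t-\ep)$. Then $\Phi_{t-\ep}(x+\ep'\xi)\in Z_{t-\ep}$, and
$$
\nu\cdot\Phi_{t-\ep}(x+\ep'\xi)=\nu\cdot P+\ep\,\big(\dot\sigma\,\xi\cdot A^T\nu+\dot\eta\,x''\cdot\nu\big)+o(\ep).
$$
Using \eqref{etadot} and \eqref{speed}, we deduce that
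$$
S:=\liminf_{\ep\to0^+}\frac{h_{Z_{t-\ep}}(\nu)-h_{Z_t}(\nu)}\ep\ge\Big(\dot\sigma+\frac{C_2}2\,p\eta\Big)\,|A^T\nu|\,H^p.
$$
By Lemma \ref{deform} and the inequality $(1+a)^{-p}\ge1-pa$, there is $C'=C'(n,s)$ such that
$$
|A^T\nu|\,H^p\ge\big(1-C'p\eta-C'p\eta_0(W/d_*)^s\big)\,H_s(\co Z_t,P)^p.
$$
We choose $C_2:=8C'$. We choose $C_3$ so large that Lemma \ref{deform} applies and $C'p\eta_0\le1/4$, which makes the last bracket at least $1/2$. Then \eqref{small} and \eqref{gode} yield
\begin{equation}\label{S}
\frac S{H_s(\co Z_t,P)^p}\ge\dot\sigma-2C'p\eta_0(W/d_*)^s\ge1-\dot g-\frac g{2\tau}\ge1-\kappa.
\end{equation}

The factor $1-\kappa$ is recovered from Lemma \ref{strict}, applied to $F^\pm:=\co Z_t^\pm-P_\pm$. The maps $\Phi_t^\pm$ do not change $y'$, and so $h_{Z_t^+}(e_n)=h_{Z_t^-}(e_n)$. Hence
$$
h_{F^-}(e_n)-h_{F^+}(e_n)=(x_+'-x_-')\cdot e_n\ge2d\ge a_1.
$$
By \eqref{back}, we can take $w=a_1$ and $L=2\Lambda^2a_1$. Thus the gain in Lemma \ref{strict} is at least $c\,a_1^{-s}\Lambda^{-8n-2}$. On the other hand, \eqref{speed} and Lemma \ref{prop}-(v) give
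$$
H^p\le\frac{CW}{\tau_0}\le C\,(1+\beta)\,\Lambda^2a_1^{-\beta},
$$
so that $H_s(\co Z_t^\pm,P_\pm)\le C\Lambda^2a_1^{-s}$ by Lemma \ref{deform}. Since $\kappa=\Lambda^{-8n-5}$ and $\Lambda$ is large, we obtain
$$
H_s(\co A_t,X)\le(1-\kappa)\,\frac{H_s(\co Z_t^+,P_+)+H_s(\co Z_t^-,P_-)}2.
$$
We raise this inequality to the power $p\ge1$, use convexity, and recall \eqref{S}. This gives $H_s(\co A_t,X)^p\le(S_++S_-)/2$, which implies \eqref{sub}. The claim is proved.
\smallskip

{\em Step 4: conclusion.} Let $\Sigma_t:=E_t\cap U''$ be the central cross-section, and let $\epsilon:=4d/D$. If $y\in\Sigma_\sigma$, then \eqref{axis} shows that
$$
q_\pm+(1-\epsilon)y=\epsilon\,(\pm De_n)+(1-\epsilon)y\in E_\sigma.
$$
These two points are fixed by $\Phi_t^+$ and $\Phi_t^-$ respectively, so their midpoint belongs to $A_t$. By \eqref{claim},
$$
(1-\epsilon)\,\Sigma_{t-\tau/(C_3p)}\subset\Sigma_t\qquad\mbox{for }\tau_0\le\tau\le\tau_1.
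$$
Starting from $\tau=\tau_0$, we go beyond $\tau=\tau_1$ after at most $Cp^2\log(2C_1)$ iterations of this inclusion. Set $t_1:=t_*-\tau_1$. By \eqref{small} and \eqref{back},
$$
\Sigma_{t_1}\subset2\,\Sigma_{t_*-\tau_0}\subset C\JJ.
$$
From here on, the constants $C$ and $c$ do not depend on $C_1$.

If $y\in E_{t_1}$ and $|y'|\le D$, then the midpoint of $y$ and $-y'$ is $y''/2\in\Sigma_{t_1}$. Therefore $|y\cdot e_1|\le Ca_1$. Let $x$ be a point of $\partial E_{t_1}$ nearest to the origin, so that $|x|\le Ca_1$. As $D/a_1$ is large, Lemma \ref{basic}-(iv) gives $H_s(E_{t_1},x)\ge c\,a_1^{-s}$. By Lemma \ref{prop}-(iv), with $q=0\in E_{t_*}$, we find $c^pa_1^{-\beta}\le Ca_1/\tau_1$. Together with Lemma \ref{prop}-(v), this yields
$$
C_1^{1+\beta}\tau_0=\tau_1\le C\,c^{-\beta/s}\,a_1^{1+\beta}\le C\,c^{-\beta/s}\,(1+\beta)\,\tau_0.
$$
This is false if $C_1$ is large enough, depending only on $n$ and $s$.
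\end{proof}

\section{An integral estimate for the fractional mean curvature}\label{S5}

In this section we prove Theorem \ref{gage}. We write $\lambda=\lambda(E)$ and $f:=H_s/\lambda-1$, and we denote by $\langle\,\cdot\,\rangle$ the average over $\partial E$. We say that $E$ is {\em $\epsilon$-close to a ball} if it lies within Hausdorff distance $\epsilon$ of $B_1$, once it has been translated and dilated so that $|E|=|B_1|$ and its barycenter is the origin.

We begin with the bodies which are close to a ball. Estimate \eqref{QA} below is a version for convex sets of the quantitative Alexandrov theorems of \cite{CN22,DKK}.

\begin{lem}\label{near}
There exist $q\ge2$ and $\epsilon>0$, depending only on $n$ and $s$, such that every convex body which is $\epsilon$-close to a ball satisfies $\langle(1+f)^q\rangle\ge1+c\,\delta(E)$.
\end{lem}

\begin{proof}
We normalize $E$ as above and write $\partial E=\{r(\omega)\,\omega\}$, with $r=1+v$. By convexity, $\epsilon':=\|v\|_{W^{1,\infty}}$ tends to zero with $\epsilon$. Let
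$$
[v]^2:=\frac1\gamma\int_{\Sp}\int_{\Sp}\big(v(\omega)-v(\tilde\omega)\big)^2K(\omega-\tilde\omega)\,d\omega\,d\tilde\omega,\qquad Q:=[v]^2+\|v\|_{L^2}^2.
$$
By \cite[Proposition 2.3]{FFMMM}, see also \cite[\S2]{CN26}, the form $[\,\cdot\,]^2$ is diagonal in spherical harmonics. Its eigenvalues are $0$ in degree $0$, $s$ in degree $1$, and at least $2ns/(n-s)$ in higher degrees. By our normalization, the components of $v$ of degrees $0$ and $1$ have size $O(\|v\|^2_{L^2})$. Thus, for small $\epsilon$,
\begin{equation}\label{gap}
[v]^2-s\|v\|_{L^2}^2\ge c\,Q.
\end{equation}

Let $x=r(\omega)\omega$ and $\Delta:=v(\omega)-v(\tilde\omega)$. Comparing $E$ with the ball $B_{r(\omega)}$, we find
$$
r(\omega)^{n-1}\big(H_s^\ep(E,x)-H_s^\ep(B_{r(\omega)},x)\big)=\frac2\gamma\int_{\Sp}\Delta\;k(\omega,\tilde\omega)\,d\tilde\omega,
$$
where
$$
k(\omega,\tilde\omega):=\int_0^1\big(r(\omega)\,r_\theta\big)^{n-1}\,K_\ep(x-r_\theta\,\tilde\omega)\,d\theta,\qquad r_\theta:=r(\omega)-\theta\Delta.
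$$
Since $|x-r_\theta\tilde\omega|^2=\theta^2\Delta^2+r(\omega)r_\theta|\omega-\tilde\omega|^2$, we have
$$
k(\omega,\tilde\omega)=(1+O(\epsilon'))\,K_\ep(\omega-\tilde\omega),\qquad|k(\omega,\tilde\omega)-k(\tilde\omega,\omega)|\le C\,|\Delta|\,K_\ep(\omega-\tilde\omega).
$$
We multiply the identity by $r(\omega)$ or by $v(\omega)$, integrate, symmetrize in $\omega$ and $\tilde\omega$, and let $\ep\to0^+$. We obtain
$$
\int_{\Sp}(H_s-r^{-s})\,r^n\,d\omega=O([v]^2),\qquad\int_{\Sp}(H_s-r^{-s})\,r^{n-1}v\,d\omega=(1+O(\epsilon'))\,[v]^2.
$$
By \eqref{mean}, the first formula says that $(n-s)\Per(E)=n|B_1|+O(Q)$. Hence $\delta(E)+|\lambda-1|\le CQ$. The second formula and \eqref{gap} then give
$$
\int_{\Sp}(H_s-\lambda)\,r^{n-1}v\,d\omega=[v]^2-s\|v\|_{L^2}^2+O(\epsilon'Q)\ge c\,Q.
$$
We may assume that $f\in L^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{QA}
\delta(E)+\|v\|_{L^2}^2\le CQ\le C\,\langle f^2\rangle.
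\end{equation}

Next, let $\alpha(\omega)$ be the angle between $\omega$ and the normal $\nu$ at $x$, so that $x\cdot\nu=r(\omega)\cos\alpha$. If the angle between $\tilde\omega$ and $\nu$ is at most $\alpha/2$, then convexity gives $r(\tilde\omega)\cos(\alpha/2)\le r(\omega)\cos\alpha$. Therefore $c\,\alpha^2\le v(\omega)-v(\tilde\omega)$. Averaging over these $\tilde\omega$, we see that $\alpha^2\le C\,\mathcal Mv$, where $\mathcal M$ is the Hardy--Littlewood maximal operator on the sphere. Thus $\langle(x\cdot\nu-1)^2\rangle\le C\|v\|_{L^2}^2$. Using \eqref{mean} and \eqref{QA}, we obtain
$$
|\langle f\rangle|=|\langle f\,(1-x\cdot\nu)\rangle|\le C''\langle f^2\rangle,
$$
where $C''$ does not depend on $\epsilon$, provided that $\epsilon$ is small.

We take $q:=6C''+7$. By Lemma \ref{basic}-(iii), we can reduce $\epsilon$ so that $f\ge-1/q$ everywhere. Taylor's formula then gives $(1+f)^q\ge1+qf+q(q-1)f^2/6$. Hence $\langle(1+f)^q\rangle\ge1+\langle f^2\rangle$, and we conclude by \eqref{QA}.
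\end{proof}

The Alexandrov theorem for $H_s$ was proved in \cite{CFSW,CFMN} for sufficiently smooth sets. We need it for arbitrary convex bodies, and we prove it by computing the first variation along the continuous Steiner symmetrization, as is done in \cite{CHVY} for aggregation equations.

\begin{lem}\label{alex}
If a convex body satisfies $H_s=\lambda$ almost everywhere on its boundary, then it is a ball.
\end{lem}

\begin{proof}
Fix $e\in\Sp$ and write $E=\{y+te:\ y\in\Omega,\ |t-b(y)|\le l(y)\}$, where $\Omega$ is the projection of $E$ onto $e^\perp$. Let $x^\pm(y):=y+(b(y)\pm l(y))\,e$ and
$$
\Psi^\ep_{y,z}(\Delta):=\int_{-l(y)}^{l(y)}\int_{-l(z)}^{l(z)}K_\ep\big(y-z+(\Delta+t-t')e\big)\,dt'\,dt.
$$
This function is even in $\Delta$ and symmetric in $y$ and $z$. It is the convolution of an even nonincreasing function of $|\Delta|$ with a strictly decreasing one. Hence its derivative is negative for $\Delta>0$ whenever $y\ne z$ are interior points of $\Omega$, and this is also true for $\ep=0$. By the definition of $H_s^\ep$,
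$$
\gamma\,\big(H_s^\ep(E,x^+(y))-H_s^\ep(E,x^-(y))\big)=-2\int_\Omega(\Psi^\ep_{y,z})'\big(b(y)-b(z)\big)\,dz.
$$
We multiply by $b(y)$, integrate and symmetrize:
$$
\gamma\int_\Omega b\,\big(H_s^\ep(E,x^+)-H_s^\ep(E,x^-)\big)\,dy=-\int_\Omega\int_\Omega\big(b(y)-b(z)\big)\,(\Psi^\ep_{y,z})'\big(b(y)-b(z)\big)\,dy\,dz.
$$
The left-hand side tends to zero as $\ep\to0^+$, by bounded convergence. The right-hand side is the integral of a nonnegative function, so Fatou's lemma shows that $b$ is constant. Thus $E$ has a hyperplane of symmetry orthogonal to every $e$, and it is a ball.
\end{proof}

\begin{lem}\label{far}
For every $\epsilon>0$ there exists $c_1=c_1(n,s,\epsilon)>0$ with the following property. If $\JJ\subset E\subset n\JJ$ and $E$ is not $\epsilon$-close to a ball, then
$$
\int_{\partial E}|f|\;x\cdot\nu\,d\mu\ge2c_1\int_{\partial E}x\cdot\nu\,d\mu.
$$
\end{lem}

\begin{proof}
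Suppose first that $\Lambda:=a_n/a_1$ is large, and write $\omega_n:=\omega\cdot e_n$, $x_n:=x\cdot e_n$ and $\nu_n:=\nu\cdot e_n$. By \eqref{linear} with $A=e_n\otimes e_n$,
$$
\int_{\partial E}H_s\,x_n\nu_n\,d\mu=\Per(E)+\frac1\gamma\int_{\Sp}\big(1-(n+s)\,\omega_n^2\big)\,N(\omega)\,d\omega.
$$
The last integral vanishes if $N(\omega)$ is replaced by $N(\omega-\omega_ne_n)$, because $N$ is homogeneous of degree $s$ and
$$
\big(1-(n+s)t^2\big)(1-t^2)^{\frac{n+s-3}2}=\frac d{dt}\Big(t\,(1-t^2)^{\frac{n+s-1}2}\Big).
$$
By subadditivity, \eqref{Nbound} and \eqref{perbound}, the error in this replacement is at most $CN(e_n)\le C\Lambda^{-s}\Per(E)$. Moreover, $\lambda\int_{\partial E}x_n\nu_n\,d\mu=\lambda|E|=(1-s/n)\Per(E)$. Hence there is $\Lambda_0=\Lambda_0(n,s)$ such that, for $\Lambda\ge\Lambda_0$,
$$
\int_{\partial E}(H_s-\lambda)\,x_n\nu_n\,d\mu\ge\frac s{2n}\,\Per(E)\ge c\,\lambda\int_{\partial E}x\cdot\nu\,d\mu.
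$$
Since $|x_n\nu_n|\le na_n|\nu_n|\le n\,x\cdot\nu$, the claim follows in this case.

For $\Lambda\le\Lambda_0$ we argue by contradiction. If the claim fails, there are convex bodies $E_j$ of volume $|B_1|$ which converge to a convex body $E$ that is not a ball, and which satisfy
$$
\int_{\partial E_j}|H_s-\lambda(E_j)|\,d\mu\to0.
$$
Volume and fractional perimeter are continuous on convex bodies, so $\lambda(E_j)\to\lambda(E)$. Every $x\in\partial E$ is therefore a limit of points $x_j\in\partial E_j$ with $H_s(E_j,x_j)\to\lambda(E)$. By Lemma \ref{basic}-(iii), we have $H_s\le\lambda(E)$ on $\partial E$, and by \eqref{mean} equality holds almost everywhere. This contradicts Lemma \ref{alex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gage}]
Let $q$ and $\epsilon$ be given by Lemma \ref{near}. If $E$ is $\epsilon$-close to a ball, the claim follows from that lemma and H\"older's inequality, for every $p\ge q$.

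Otherwise, Lemma \ref{far} and \eqref{mean} give $\langle f_+\,x\cdot\nu\rangle\ge c_1\langle x\cdot\nu\rangle$. Since $a_1\le x\cdot\nu\le na_n$, we deduce that $\langle(f-c_1/2)_+\rangle\ge c\,a_1/a_n$. Therefore
$$
\langle(1+f)^p\rangle\ge(1+c_1/2)^{p-1}\,\langle(f-c_1/2)_+\rangle\ge c\,(1+c_1/2)^{p-1}\,\frac{a_1}{a_n}\ge(1+c_1/4)^p,
$$
provided that $p\ge C(1+\log(a_n/a_1))$.
\end{proof}

\section{Convergence to a sphere}\label{S6}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{evol} and H\"older's inequality, for almost every $t$
$$
\frac d{dt}\,\delta(E_t)=-\frac n{\Per(E_t)}\int_{\partial E_t}H_s^p\,(H_s-\lambda)\,d\mu\le-\frac{n\,\big(\langle H_s^p\rangle^{1/p}-\lambda\big)}{\Per(E_t)}\int_{\partial E_t}H_s^p\,d\mu.
$$
Hence, whenever Theorem \ref{gage} applies to $E_t$,
\begin{equation}\label{decay}
\frac d{dt}\,\delta(E_t)\le c\,\min\{\delta(E_t),1\}\,\frac d{dt}\log|E_t|\le0.
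\end{equation}

Let $p\ge p_1$. By Theorem \ref{radii}, there is a time $t_*\in(0,T)$ at which the ratio of the radii is at most $2n\,p^{C_0}$. As long as $\delta(E_t)\le\delta(E_{t_*})$, the second estimate in \eqref{perbound} gives
\begin{equation}\label{ratio}
\rout{E_t}/\rin{E_t}\le C\,p^{nC_0}.
\end{equation}
We choose $p_0\ge p_1$ so large that, for all $p\ge p_0$, Theorem \ref{gage} applies to every body whose ratio of radii is at most twice the right-hand side of \eqref{ratio}. This is possible because that theorem only requires $p$ to dominate the logarithm of the ratio. By continuity, \eqref{decay} and \eqref{ratio} then hold on the whole interval $[t_*,T)$.

From now on, the constants may also depend on $p$ and $E_0$. By \eqref{ratio} and Lemma \ref{prop}-(v), the radii of $E_t$ are comparable to $R(t)$. In particular, $E_t$ shrinks to a point $x_*$. Integrating \eqref{decay}, we obtain $\delta(E_t)\le C|E_t|^c\le C(T-t)^{c'}$ for some $c'>0$.

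The quantitative fractional isoperimetric inequality \cite[Theorem 1.1]{FFMMM} states that every set $E$ with $|E|=|B_1|$ satisfies
$$
\min_z|E\triangle B_1(z)|^2\le C\,\big(\Per(E)-\Per(B_1)\big).
$$
For convex bodies with bounded ratio of radii, the Hausdorff distance from $B_1(z)$ is at most $C|E\triangle B_1(z)|^{1/n}$. Hence there are points $z_t$, radii $r_t$ and an exponent $a>0$ such that, for $t$ close to $T$,
$$
B_{(1-\epsilon_t)r_t}(z_t)\subset E_t\subset B_{(1+\epsilon_t)r_t}(z_t),\qquad\epsilon_t:=C(T-t)^a.
$$
We let these two balls evolve and apply Lemma \ref{avoid}. Comparing the extinction times, we find $|r_t-R(t)|\le C\epsilon_tR(t)$. At the time $t':=(t+T)/2$, we find that $E_{t'}$ is within distance $C\epsilon_tR(t)$ of $B_{R(t')}(z_t)$. Therefore $|z_{t'}-z_t|\le C\epsilon_tR(t)$, and summing a geometric series gives $|z_t-x_*|\le C\epsilon_tR(t)$. This proves that $(E_t-x_*)/R(t)$ converges to the unit ball in the Hausdorff distance, at the rate $(T-t)^a$.

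Finally, Lemma \ref{prop}-(iv), with $t''=T$ and $q=x_*$, gives $H_s^p\le CR(t)^{-\beta}$ on $\partial E_t$. Thus the rescaled bodies have uniformly bounded fractional mean curvature. By \cite[\S2]{JL23}, a convex body which lies between two fixed concentric balls and has bounded fractional mean curvature is a radial graph with bounded $C^{1,s}$ norm. The convergence in $C^{1,\alpha}$ for $\alpha<s$ follows by interpolation.
\end{proof}

\begin{thebibliography}{CFMN18}

\bibitem[ALL97]{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, Convex viscosity solutions and state constraints, {\em J. Math. Pures Appl.} 76 (1997).

\bibitem[And94]{A94} B. Andrews, Harnack inequalities for evolving hypersurfaces, {\em Math. Z.} 217 (1994).

\bibitem[And98]{A98} B. Andrews, Evolving convex curves, {\em Calc. Var. Partial Differential Equations} 7 (1998).

\bibitem[AM12]{AM} B. Andrews and J. McCoy, Convex hypersurfaces with pinched principal curvatures and flow of convex hypersurfaces by high powers of curvature, {\em Trans. Amer. Math. Soc.} 364 (2012).

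\bibitem[BL23]{BL} T. Bourni and M. Langford, Differential Harnack inequalities via concavity of the arrival time, {\em Comm. Anal. Geom.} 31 (2023).

\bibitem[BCD17]{BCD} S. Brendle, K. Choi and P. Daskalopoulos, Asymptotic behavior of flows by powers of the Gaussian curvature, {\em Acta Math.} 219 (2017).

\bibitem[CFSW18]{CFSW} X. Cabr\'e, M. M. Fall, J. Sol\`a-Morales and T. Weth, Curves and surfaces with constant nonlocal mean curvature: meeting Alexandrov and Delaunay, {\em J. Reine Angew. Math.} 745 (2018).

\bibitem[CRS10]{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, Nonlocal minimal surfaces, {\em Comm. Pure Appl. Math.} 63 (2010).

\bibitem[CHVY19]{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics, {\em Invent. Math.} 218 (2019).

\bibitem[CN22]{CN22} A. Cesaroni and M. Novaga, Stability of the ball under volume preserving fractional mean curvature flow, arXiv:2204.04923.

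\bibitem[CN26]{CN26} A. Cesaroni and M. Novaga, Stability and bifurcation of shrinking spheres for the fractional mean curvature flow, arXiv:2611.30246.

\bibitem[CMP15]{CMP} A. Chambolle, M. Morini and M. Ponsiglione, Nonlocal curvature flows, {\em Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem[CNR17]{CNR} A. Chambolle, M. Novaga and B. Ruffini, Some results on anisotropic fractional mean curvature flows, {\em Interfaces Free Bound.} 19 (2017).

\bibitem[CSV18]{CSV} E. Cinti, C. Sinestrari and E. Valdinoci, Convex sets evolving by volume preserving fractional mean curvature flows, arXiv:1811.08651.

\bibitem[CFMN18]{CFMN} G. Ciraolo, A. Figalli, F. Maggi and M. Novaga, Rigidity and sharp stability estimates for hypersurfaces with constant and almost-constant nonlocal mean curvature, {\em J. Reine Angew. Math.} 741 (2018).

\bibitem[DKK23]{DKK} D. De Gennaro, A. Kubin and A. Kubin, Asymptotic of the discrete volume-preserving fractional mean curvature flow via a nonlocal quantitative Alexandrov theorem, {\em Nonlinear Anal.} 228 (2023).

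\bibitem[FFMMM15]{FFMMM} A. Figalli, N. Fusco, F. Maggi, V. Millot and M. Morini, Isoperimetry and stability properties of balls with respect to nonlocal energies, {\em Comm. Math. Phys.} 336 (2015).

\bibitem[Gag83]{Gage} M. Gage, An isoperimetric inequality with applications to curve shortening, {\em Duke Math. J.} 50 (1983).

\bibitem[GH86]{GH} M. Gage and R. S. Hamilton, The heat equation shrinking convex plane curves, {\em J. Differential Geom.} 23 (1986).

\bibitem[Ham95]{Ha} R. S. Hamilton, Harnack estimate for the mean curvature flow, {\em J. Differential Geom.} 41 (1995).

\bibitem[Hui84]{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, {\em J. Differential Geom.} 20 (1984).

\bibitem[Imb09]{Imbert} C. Imbert, Level set approach for fractional mean curvature flows, {\em Interfaces Free Bound.} 11 (2009).

\bibitem[JL20]{JL20} V. Julin and D. A. La Manna, Short time existence of the classical solution to the fractional mean curvature flow, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020).

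\bibitem[JL23]{JL23} V. Julin and D. A. La Manna, Convergence of the volume preserving fractional mean curvature flow for convex sets, arXiv:2307.03912.

\bibitem[LWZZ26]{LWZZ} T. Luo, Y. Wei, R. Zhang and R. Zhou, Entropy and round-point convergence for the $\sigma_k$-curvature flow, arXiv:2611.03249.

\bibitem[LXYZ24]{LXYZ} E. Lutwak, D. Xi, D. Yang and G. Zhang, Chord measures in integral geometry and their Minkowski problems, {\em Comm. Pure Appl. Math.} 77 (2024).

\bibitem[Sch06]{Sch} F. Schulze, Convexity estimates for flows by powers of the mean curvature, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 5 (2006).

\end{thebibliography}

\end{document}
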